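\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\rad}{\mathfrak r}
\newcommand{\GG}{\mathbf G}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\oP}{o_{\PP}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
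\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\begin{center}
\Large Weak Couplings and Tied Lyapunov Exponents

\bigskip
\normalsize Claude. Autonomous unpublished manuscript
\end{center}
\bigskip

{\sc abstract}: A weak coupling between subsystems that grow at the same average
rate in a random environment can raise their joint growth rate by more than any power
of the coupling strength $\eps$. For several $2\times2$ models, the gain is known to be
asymptotic to a constant divided by $\log(1/|\eps|)$. We prove that this law holds in
every dimension. For every holomorphic family of i.i.d.\ invertible matrices with a
finite second logarithmic moment, each Lyapunov exponent satisfies
$L_j(\eps)=L_j(0)+(\kappa_j+o(1))/\log(1/|\eps|)$ for a finite constant $\kappa_j$. No
positivity, irreducibility, or smoothness of the distribution is assumed. The constants
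come from an \emph{optimal switching problem}. Each dominant irreducible component of
the unperturbed product contributes a Brownian motion, and moving between components
incurs a cost given by an order of vanishing at $\eps=0$. Finally, we compute the
constant at balanced hyperbolic critical points without sign conditions, and obtain the
leading asymptotics for random-field Potts chains and for rare migration among equally
good sites.

\smallskip
{\sc keywords}: Random matrix products; Lyapunov exponents; Singular perturbation;
Derrida--Hilhorst singularity; Brownian last passage percolation; Rare migration.

\section{Introduction}

Consider a population living at two sites whose yearly log growth rates fluctuate around
a common mean. Without migration, the population grows at that mean rate. Over $n$ years,
however, the cumulative log growth at the two sites differs by an amount of order
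$\sqrt n$. If a fraction $\eps$ migrates each year, a lineage can change sites at a
logarithmic cost of $\log(1/\eps)$. A change then pays for itself about once every
$\log^2(1/\eps)$ years, and the growth rate rises by an amount of order
$1/\log(1/\eps)$.\footnote{The same matrices describe the Ising chain in a centered
random field at strong coupling, where the singularity was studied by \citet{DH83} and
\citet{NL86}.}

This is one instance of a general perturbation problem. A product of independent random
matrices depends on a parameter $\eps$, and several of its Lyapunov exponents are tied
at $\eps=0$. Does the change in each exponent, multiplied by $\log(1/|\eps|)$, always
converge? If it does, which features of the matrices determine the limit?

Exact answers are known for several $2\times2$ models. For the random-field Ising
transfer matrix, \citet{GG22} and \citet{CGGH25} obtain sharp expansions, and
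\citet{C24} identifies the leading coefficient; see also \citet{C25}. \citet{DSS24}
find the coefficient for more general perturbations of real diagonal $2\times2$
matrices, provided that the two off-diagonal perturbations have fixed signs. They leave
the other cases open. In higher dimensions, \citet{ST18} study nonnegative perturbations
of diagonal matrices. They bound the normalized gain from below and, under sub-Gaussian
tails, from above, but do not obtain a limit.\footnote{A limit is known in a related
continuous-time model with positive weights and Gaussian noise, the parabolic Anderson
model at small diffusivity \citep{CKM01}.}

A second line of work concerns the regularity of the exponents as functions of a
compactly supported law. They are continuous \citep{BV17,AEV23}. In dimension two they
are pointwise log-H\"older continuous \citep{TV20}. In higher dimensions,
\citet{LV26} prove log-H\"older continuity at semisimple laws whose exponents all
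coincide, and \citet{B26} proves pointwise H\"older continuity of a simple top exponent.
These results allow general perturbations of the law, and their conclusions are
inequalities.

Three obstacles separate these results from a general asymptotic formula. The
two-dimensional arguments rely on a scalar random recursion, which has no direct
counterpart for larger matrices. Without positivity, the contributions of different
lineages can cancel. Finally, the unperturbed matrices may have noncommuting blocks,
repeated blocks, and nonzero entries between blocks. The strength of the coupling then
cannot be read from individual entries.

We prove that the limit exists for every Lyapunov exponent of every holomorphic family
of invertible matrices with a finite second logarithmic moment
(Theorem~\ref{thm:main}). The law may be discrete or unbounded, the entries may be
complex, and $\eps$ may approach zero from any direction. To our knowledge, existence of
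the limit was open even for positive perturbations of diagonal $3\times3$ matrices.

We also identify the limit (Theorem~\ref{thm:formula}). After an algebraic reduction,
each irreducible component of the unperturbed product with maximal exponent gives rise
to a Brownian motion. A path collects the increments of one of these motions at a time
and pays for changing between them. The cost of an itinerary is an order of vanishing in
the algebra generated by the family. The limit is the long-run value per unit time of
the best path. When the components lie on a directed cycle and their pairwise
differences have equal variances, we evaluate it in closed form.

Several ingredients of the proof have earlier sources. Optimization over lineages
underlies the arguments of \citet{CKM01} and \citet{ST18} for positive systems.
\citet{LS26} expand along paths of classes, graded by their total order in $\eps$, to
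analyze a single nearly reducible Metzler matrix; our upper bound applies an expansion
of this kind to random products. Lifted idempotents are a standard tool for families of
representations \citep{BC09}, and \citet{DF19} relate orders of vanishing to Lyapunov
exponents for families with poles. The main new step is the lower bound. We set aside
short blocks of the random product, use multilinearity to exclude cancellation, and
reconstruct the contribution of any chosen itinerary inside the algebra.

Section~\ref{sec:setting} states the general law. Sections~\ref{sec:classes}
and~\ref{sec:switching} construct the Brownian motions and the costs and give the
formula for the limit. Section~\ref{sec:explicit} treats perturbations of diagonal
matrices and the applications. Preliminary results and proofs are in the appendices.

\section{Random Families and Lyapunov Exponents}\label{sec:setting}

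Fix $d\geq1$ and an open disc $\DD\subset\CC$ centered at zero. A \emph{family} is a
random holomorphic map $A:\DD\to\GL_d(\CC)$. Its law $\mu$ is a Borel probability
measure for the topology of locally uniform convergence. Set
\[
 N(A)=\sup_{z\in\DD}\max\{\|A(z)\|,\|A(z)^{-1}\|\}.
\]

\begin{assumption}[Second moment]\label{ass:moment}
$\EE(\log N(A))^2<\infty$.
\end{assumption}

After shrinking $\DD$, the assumption holds whenever $A$ takes finitely many values. It
also holds if $A(z)=D(I+zC)$, where $C$ is bounded and $\log\|D\|$ and $\log\|D^{-1}\|$
are square integrable.

Let $(A_i)$ be independent copies of $A$. Write $P_{a,b}=A_b\cdots A_{a+1}$ for
$a\leq b$, and $P_n=P_{0,n}$. The Lyapunov exponents $L_1(z)\geq\cdots\geq L_d(z)$ are
defined by
\[
 L_1(z)+\cdots+L_j(z)=\lim_{n\to\infty}\frac1n\EE\log\|{\wedge^j}P_n(z)\|.
\]

\begin{theorem}[Inverse-logarithmic law]\label{thm:main}
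Under Assumption~\ref{ass:moment}, the limit
\[
 \kappa_j=\lim_{\eps\to0,\ \eps\in\CC}\bigl(L_j(\eps)-L_j(0)\bigr)\log\frac1{|\eps|}
\]
exists and is finite for every $j$. The sum $\kappa_1+\cdots+\kappa_j$ is nonnegative,
and it vanishes if $j=d$ or $L_j(0)>L_{j+1}(0)$.
\end{theorem}

At this order, therefore, only tied exponents move, and each group of tied exponents
keeps its average. The theorem also shows that every exponent has modulus of continuity
$O(1/\log(1/|\eps|))$ along the family. The examples of Section~\ref{sec:explicit} show
that this modulus cannot be improved.

The function $L_1$ is subharmonic. Its Riesz measure
$\mathfrak m=(2\pi)^{-1}\Delta L_1$ is the analogue of the bifurcation current of
\citet{DD12}. Since the limit in Theorem~\ref{thm:main} does not depend on the direction
of approach, it determines the mass of small discs.

\begin{corollary}\label{cor:riesz}
Under Assumption~\ref{ass:moment},
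$\mathfrak m\{|z|<r\}=(\kappa_1+o(1))/\log^2r$ as $r\downarrow0$.
\end{corollary}

Applying a formula for $\kappa_1$ to the exterior powers of $A$ gives all the other
coefficients. From now on we concentrate on the top exponent and write $\lambda=L_1(0)$.

\section{Class Structure and Switching Costs}\label{sec:classes}

The formula for $\kappa_1$ has two inputs. One is a covariance matrix, which depends only
on $A(0)$. The other is a system of integer costs, which depends only on the support of
$\mu$.

\subsection{The algebra of the family}

Let $\OO$ be the ring of germs of holomorphic functions at zero. For $x\in M_d(\OO)$,
let $\ord x$ be the least order of vanishing of its entries. A \emph{word} is a finite
product of elements of $\supp\mu$, with the empty product equal to $I$. Let
$\Lambda\subset M_d(\OO)$ be the $\OO$-linear span of the words. It is an
$\OO$-algebra.

\begin{assumption}[Reduced family]\label{ass:reduced}
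The Zariski closure $\GG$ of $\{g(0):g\text{ a word}\}$ in $\GL_d(\CC)$ is connected.
Moreover, $z^hM_d(\OO)\subset\Lambda$ for some integer $h\geq1$.
\end{assumption}

The first condition rules out permutations of blocks at $z=0$. The second says that the
family is irreducible for small $z\neq0$, and it places no restriction on reducibility
at $z=0$. Neither condition entails a loss of generality.

\begin{proposition}\label{prop:reduction}
Under Assumption~\ref{ass:moment}, there are a number $\bar\tau\geq1$, an integer
$p\geq1$, and finitely many families $A^{(i)}$ satisfying
Assumptions~\ref{ass:moment} and~\ref{ass:reduced} whose top exponents obey
\[
 \bar\tau L_1(t^p)=\max_iL_1^{(i)}(t)
 \qquad\text{for all sufficiently small }t\in\CC.
\]
\end{proposition}

\subsection{Classes and their Brownian motions}

Choose a composition series of $\CC^d$ under the algebra $\{x(0):x\in\Lambda\}$. Let
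$\rho_1,\ldots,\rho_m$ represent the distinct isomorphism types of its irreducible
factors, regarded as representations of $\Lambda$, and let $d_1,\ldots,d_m$ be their
dimensions. We call the indices $1,\ldots,m$ \emph{classes}. Let $\lambda_k$ be the top
Lyapunov exponent of $\rho_k(A)$. Then $\lambda=\max_k\lambda_k$, and we call class $k$
\emph{dominant} if $\lambda_k=\lambda$.

\begin{proposition}\label{prop:clt}
Under Assumptions~\ref{ass:moment} and~\ref{ass:reduced}, there is an $\RR^m$-valued
martingale $(S_n)$, with $S_0=0$ and stationary ergodic square-integrable increments,
such that for every class $k$,
\[
 \max_{0\leq a\leq b\leq n}
 \bigl|\log\|\rho_k(P_{a,b})\|-(b-a)\lambda_k-(S^k_b-S^k_a)\bigr|=\oP(\sqrt n).
\]
\end{proposition}

The martingale is that of \citet{BQ16a}. The proposition records that it approximates
the norms on all subintervals at once. Let $B=(B_1,\ldots,B_m)$ be a centered Brownian
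motion with covariance matrix $\Sigma=\Cov(S_1)$. Thus $\Sigma$ is the covariance in the
joint central limit theorem for the variables $\log\|\rho_k(P_n)\|$.

\subsection{Costs of itineraries}

By Wedderburn's theorem, $\rho=\bigoplus_k\rho_k$ maps $\Lambda$ onto
$\bigoplus_kM_{d_k}(\CC)$. Lemma~\ref{lem:algebra} provides a unital $\CC$-algebra
homomorphism
\[
 s:\bigoplus_kM_{d_k}(\CC)\to\Lambda,\qquad \rho\circ s=\mathrm{id}.
\]
Fix one, and let $e_k$ be the image under $s$ of the identity of the $k$-th summand. The
$e_k$ are orthogonal idempotents with sum $I$.

An \emph{itinerary} with $p$ switches is a sequence $\pi=(k_0,\ldots,k_p)$ of dominant
classes in which neighbors are distinct. Its \emph{cost} is
\begin{equation}\label{eq:cost}
 w(\pi)=\min_{x_1,\ldots,x_p\in\Lambda}
 \ord\bigl(e_{k_p}x_pe_{k_{p-1}}\cdots x_1e_{k_0}\bigr).
\end{equation}
Deleting entries of $\pi$ and merging equal neighbors cannot increase the cost. Under
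Assumption~\ref{ass:reduced},
\begin{equation}\label{eq:costbounds}
 \lfloor p/d\rfloor\leq w(\pi)\leq hp.
\end{equation}
The lower bound follows from Lemma~\ref{lem:algebra}(i), because
$e_k\Lambda e_l\subset\ker\rho$ for $k\neq l$. For the upper bound, take $x_i=z^hc_i$,
with constant matrices $c_i$ such that $e_{k_p}(0)c_p\cdots c_1e_{k_0}(0)\neq0$.

A single switch can be free, as happens when $A(0)$ is triangular but not diagonal. By
\eqref{eq:costbounds}, repeated switching is never free.

\section{Optimal Switching and the Logarithmic Coefficient}\label{sec:switching}

A \emph{path} $\gamma$ on $[t,t']$ consists of an itinerary $(k_0,\ldots,k_p)$ and times
$t=t_0\leq t_1\leq\cdots\leq t_{p+1}=t'$. Its cost $w(\gamma)$ is that of its itinerary.
For a bounded function $f$ with values in $\RR^m$ and for $\theta>0$, set
\[
 \gain(\gamma,f)=\sum_{i=0}^p\bigl(f_{k_i}(t_{i+1})-f_{k_i}(t_i)\bigr),
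 \qquad
 H^\theta_{t,t'}(f)=\sup_\gamma\{\gain(\gamma,f)-\theta w(\gamma)\}.
\]
We abbreviate $H_T=H^1_{0,T}$. The path is chosen with knowledge of all of $f$, so
$H_T(B)$ is a Brownian last passage value with switching costs.

\begin{theorem}[Formula for the coefficient]\label{thm:formula}
Under Assumptions~\ref{ass:moment} and~\ref{ass:reduced}, the limit $\kappa_1$ exists,
is finite, and satisfies
\begin{equation}\label{eq:formula}
 \frac{\EE H_T(B)-h}{T}\leq\kappa_1\leq\frac{\EE H_T(B)}{T}
 \qquad\text{for every }T>0.
\end{equation}
In particular, $\kappa_1=\lim_{T\to\infty}\EE H_T(B)/T\geq0$. It is strictly positive if
and only if $\Var(B_k(1)-B_l(1))>0$ for some dominant classes $k$ and $l$.
\end{theorem}

The sizes and signs of the perturbation thus matter only through the costs. Given the
dominant classes and the costs, the law matters only through $\Sigma$. For a family that
is not reduced, Proposition~\ref{prop:reduction} gives
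\begin{equation}\label{eq:general}
 \kappa_1=\frac p{\bar\tau}\max\bigl\{\kappa_1^{(i)}:L_1^{(i)}(0)=\bar\tau\lambda\bigr\}.
\end{equation}

Theorem~\ref{thm:formula} rests on two estimates at the time scale on which switching
becomes profitable. Fix $T>0$ and, for small $\eps\neq0$, set
\[
 \Gamma=\log(1/|\eps|),\qquad n=\lfloor T\Gamma^2\rfloor,\qquad
 f^\eps(t)=S_{t\Gamma^2}/\Gamma\quad(0\leq t\leq T),
\]
with $S$ interpolated linearly. By the martingale invariance principle, $f^\eps$
converges in law to $B$ as $\eps\to0$. Write $\|x\|_r=\sup_{|z|\leq r}\|x(z)\|$.

\begin{proposition}[Upper bound]\label{prop:upper}
Let Assumptions~\ref{ass:moment} and~\ref{ass:reduced} hold, and let
$0<\theta'<\theta\leq1$. Then, uniformly over $0\leq a\leq b\leq n$,
\[
 \log\|P_{a,b}\|_{|\eps|^\theta}
 \leq(b-a)\lambda+\Gamma H^{\theta'}_{a/\Gamma^2,\,b/\Gamma^2}(f^\eps)+\oP(\Gamma).
\]
\end{proposition}

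\begin{proposition}[Lower bound]\label{prop:lower}
Let Assumptions~\ref{ass:moment} and~\ref{ass:reduced} hold. For any deterministic unit
vectors $v_\eps\in\CC^d$,
\[
 \log\|P_n(\eps)v_\eps\|\geq n\lambda+\Gamma\bigl(H_T(f^\eps)-h\bigr)-\oP(\Gamma).
\]
\end{proposition}

The loss $h\Gamma$ in the lower bound accounts for an unfavorable initial vector. It does
not grow with $T$, so its effect on the growth rate disappears when long blocks are
concatenated. The upper bound is stated on discs larger than $|z|\leq|\eps|$ because the
proof of the lower bound uses it there.

\section{Diagonal Limits and Explicit Coefficients}\label{sec:explicit}

\subsection{Shortest paths and cycles}

When $A(0)$ is diagonal, the costs are distances in a weighted graph. The graph must be
read in a suitable basis. For example, conjugating a diagonal family by a deterministic
matrix $I+zC$ creates off-diagonal entries but leaves the exponents unchanged.

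\begin{proposition}\label{prop:diagonal}
Let Assumption~\ref{ass:moment} hold, and suppose that
$A(0)=\diag(\e^{X_1},\ldots,\e^{X_d})$, where the $X_i$ are real and no two are almost
surely equal.
\begin{enumerate}
\item There is a deterministic $Q\in\GL_d(\OO)$ with $Q(0)=I$ such that
$Q^{-1}\Lambda Q$ contains the coordinate projections. One may take $Q=I$ if
$A(0)^{-1}A$ is independent of $X$ and no difference $X_i-X_j$, $i\neq j$, is almost
surely constant.
\item For $i\neq j$, let $w_{ij}\in\{1,2,\ldots,\infty\}$ be the least order of the
$(j,i)$ entry of $Q^{-1}gQ$ over $g\in\supp\mu$. Let $\bar w_{ij}$ be the directed
distance from $i$ to $j$ for these edge lengths. If all distances are finite, then
$Q^{-1}AQ$ satisfies Assumption~\ref{ass:reduced}, and Theorem~\ref{thm:formula}
applies with
\[
 \lambda_k=\EE X_k,\qquad\Sigma=\Cov(X),\qquad
 w(k_0,\ldots,k_p)=\sum_{i=1}^p\bar w_{k_{i-1}k_i}.
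\]
\end{enumerate}
\end{proposition}

If some distance is infinite, the conjugated family is block triangular after a
permutation of coordinates, and its diagonal blocks can be treated separately. For
cycles, the switching problem can be solved exactly.

\begin{proposition}[Cycles]\label{prop:cycle}
Let Assumptions~\ref{ass:moment} and~\ref{ass:reduced} hold, with dominant classes
$1,\ldots,q$, where $q\geq2$. Suppose that the cost of an itinerary is the distance it
travels along the directed cycle $1\to2\to\cdots\to q\to1$, whose edges have nonnegative
integer lengths with sum $W>0$. If $\Var(B_k(1)-B_l(1))=\sigma^2$ for all distinct
dominant $k$ and $l$, then
\[
 \kappa_1=\frac{(q-1)\sigma^2}{2W}.
\]
\end{proposition}

\subsection{Balanced hyperbolic critical points}

With two classes, the conditions on the graph and the variances hold automatically.

\begin{corollary}\label{cor:two}
Let $d=2$, let Assumption~\ref{ass:moment} hold, and suppose that
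\[
 A(z)=\diag(a_1,a_2)+z\,(b_{ij})+O(z^2),\qquad a_1,a_2>0,
\]
where $\log(a_1/a_2)$ has mean zero and variance $\sigma^2>0$. Then
\[
 \kappa_1=-\kappa_2=\frac{\sigma^2}{2W},\qquad W=w_{12}+w_{21}\in\{2,3,\ldots,\infty\}.
\]
If neither $b_{12}$ nor $b_{21}$ is almost surely a fixed multiple of $a_1-a_2$, then
$W=2$ and $\kappa_1=\sigma^2/4$.
\end{corollary}

\citet{DSS24} obtain the value $\sigma^2/4$, with an error bound, for smooth, compactly
supported real families in which $b_{12}$ and $b_{21}$ each have a fixed sign. They call
these critical points rotating or confined, according to the signs. Since $a_1-a_2$
takes both signs, the last condition of the corollary holds in both cases. For
holomorphic families, Corollary~\ref{cor:two} settles the remaining cases and shows that
every exceptional value is of the form $\sigma^2/(2W)$.

\subsection{Potts chains and rare migration}

The $d$-state Potts chain with coupling $J$ and random field $X$ has transfer matrix
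$\e^JA(\e^{-J})$, where
\[
 A(z)=\diag(\e^{X_1},\ldots,\e^{X_d})\bigl(I+z(\mathbf 1\mathbf 1^{\top}-I)\bigr).
\]
Suppose that the $X_i$ are centered and uncorrelated, with common variance
$\vartheta^2\in(0,\infty)$. By Proposition~\ref{prop:diagonal} and Brownian scaling,
the free energy density satisfies
\[
 F(J)=J+\frac{c_d\vartheta^2+o(1)}{J},\qquad J\to\infty.
\]
Here $c_d$ is the long-run value of switching at unit cost among $d$ independent
standard Brownian motions. It does not depend on the law of the field.
Proposition~\ref{prop:cycle} gives $c_2=1/2$, in agreement with the Ising result of
\citet{C24}, and comparison with a cycle gives $c_d\geq(d-1)/d$.

The migration model of \citet{ST18} is $A(z)=\diag(\e^{X_1},\ldots,\e^{X_d})(I+zC)$,
where $C$ is bounded and nonnegative and may depend on $X$. Theorem~\ref{thm:main}
shows that the lower and upper limits in their Theorem~1 coincide. It also shows that
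they are finite whenever $X$ has finite variance. This excludes the slower convergence
that they raise as a possibility for tails that are not sub-Gaussian.

For an explicit case, suppose that migration follows a directed cycle through $d$ sites
with equal means, that $C$ is independent of $X$, and that
$\Var(X_i-X_j)=\sigma^2>0$ for $i\neq j$. Then
\[
 L_1(\eps)-L_1(0)\sim\frac{(d-1)\sigma^2}{2d\log(1/\eps)}.
\]
The earlier lower bound for the coefficient in this case is $\sigma^2/(2\pi)$.

\section{Conclusion}

Along any holomorphic family of i.i.d.\ invertible matrices with a finite second
logarithmic moment, the Lyapunov spectrum has a first-order expansion in
$1/\log(1/|\eps|)$. The coefficients are determined by the Gaussian fluctuations of the
tied components and by the orders at which those components are coupled. Our argument
gives no rate for the remainder, whereas rates are known in the $2\times2$ models
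discussed above. Evaluating the switching problem beyond cycles, beginning with the
Potts constant $c_3$, also remains open.

\bigskip
\begin{center}\textsc{\large Appendix}\end{center}
\appendix

\section{Notation and Preliminaries}

\subsection{Notation}

Limits as $\eps\to0$ are taken along an arbitrary sequence. We write $\oP(u)$ for a
random quantity whose ratio to $u$ tends to zero in probability. Positive constants $c$
and $C$ may depend on the family and on parameters fixed before $\eps\to0$. We use the
Schwarz lemma in the form
\begin{equation}\label{eq:schwarz}
 \|x\|_{r'}\leq(r'/r)^j\|x\|_r\qquad\text{if }r'\leq r\text{ and }\ord x\geq j.
\end{equation}
Stationarity and square integrability imply that
\begin{equation}\label{eq:max}
 \max_{i\leq n}\log N(A_i)+\max_{i\leq n+1}\|S_i-S_{i-1}\|=\oP(\sqrt n).
\end{equation}

\subsection{Results on random products}

We use the following results for i.i.d.\ invertible complex matrices $(g_i)$ such that
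$\log\|g_1\|$ and $\log\|g_1^{-1}\|$ are square integrable. For a point $x=\CC v$ of
projective space, write $\|gx\|=\|gv\|/\|v\|$. A semigroup is \emph{strongly
irreducible} if it preserves no finite union of proper nonzero subspaces. It is
\emph{proximal} if scalar multiples of its elements accumulate at a matrix of rank one.

\begin{enumerate}[label=(F\arabic*)]
\item If the $g_i$ are block triangular, their top exponent is the largest of the top
exponents of the diagonal blocks \citep{FK83}.

\item Suppose that the semigroup generated by the support is strongly irreducible. Then
there are an integer $\alpha\geq1$ and a strongly irreducible proximal subquotient
$\rho'$ of the $\alpha$-th exterior power such that
$\log\|\rho'(g)\|-\alpha\log\|g\|$ is bounded on the semigroup
\citep[Section~4]{BQ16a}.

\item Suppose that the semigroup is strongly irreducible and proximal. Then there is a
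unique stationary probability $\nu$ on projective space, and it vanishes on proper
projective subspaces. For a two-sided sequence $(g_i)$, there are points $x_i$ of law
$\nu$, given by a fixed measurable function of $(g_i,g_{i-1},\ldots)$, with
$x_{i+1}=g_{i+1}x_i$. There is also a continuous function $\psi$ such that
$\EE[\log\|g_1x\|+\psi(g_1x)-\psi(x)]$ equals the top exponent for every $x$. See
\citet{BQ16b} and \citet[Section~4]{BQ16a}.
\end{enumerate}

We also use the invariance principle for vector martingales with stationary ergodic
square-integrable increments, which follows from \citet[Theorem~7.1.4]{EK86}. Finally,
we need three standard facts on complex linear algebraic groups. The Zariski closure of
a subsemigroup is a group, homomorphic images are closed, and an algebraic group of
unipotent elements is connected.

\subsection{Lifting the classes}

Let $\rad=\ker\rho$, and let $E^k_{ij}$ denote the matrix units of $M_{d_k}(\CC)$. The
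next lemma is classical and does not use Assumption~\ref{ass:reduced}.

\begin{lemma}\label{lem:algebra}
\leavevmode
\begin{enumerate}
\item A product of elements of $\Lambda$ with at least $q$ factors in $\rad$ has order at
least $\lfloor q/d\rfloor$. Moreover, $x^d\in z\Lambda$ for $x\in\rad$.
\item If $x\in\Lambda$ and $x(0)$ is invertible, then $x^{-1}\in\Lambda$.
\item There is a unital $\CC$-algebra homomorphism $s$ with $\rho\circ s=\mathrm{id}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\in\rad$, then $x(0)$ maps each member of the composition series into the preceding
one. Hence a product of $d$ elements of the ideal $\rad$ vanishes at zero, which gives
the first claim. In particular, $x(0)$ is nilpotent, so the nonleading coefficients of
the characteristic polynomial of $x$ lie in $z\OO$. The second claim of (i), and also
(ii), now follow from the Cayley--Hamilton theorem.

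For (iii), choose $x\in\Lambda$ such that $\rho(x)$ is diagonal with distinct entries.
These entries form the spectrum of $x(0)$. The corresponding Riesz projections $p^k_i$
of $x(z)$ are polynomials in $x$ over $\OO$. They are therefore orthogonal idempotents
in $\Lambda$ with sum $I$, and $\rho(p^k_i)=E^k_{ii}$.

Fix $k$ and drop it from the notation. Lift $E_{i1}$ and $E_{1i}$ to
$u_i\in p_i\Lambda p_1$ and $v_i\in p_1\Lambda p_i$, with $u_1=v_1=p_1$. By (ii),
applied to $I-p_1+v_iu_i$, the element $v_iu_i$ is invertible in $p_1\Lambda p_1$. We
may thus arrange that $v_iu_i=p_1$. Then $p_i-u_iv_i$ is an idempotent in $\rad$, so it
vanishes by (i). Setting $s(E_{ij})=u_iv_j$ gives the homomorphism.
\end{proof}

\subsection{The switching functional}

Let $\omega_f(u)=\max_k\sup_{|t-t'|\leq u}|f_k(t)-f_k(t')|$.

\begin{lemma}\label{lem:H}
Let $\theta>0$.
\begin{enumerate}
\item On a compact set $\KK\subset C([0,T],\RR^m)$, the values $H^\theta_{t,t'}(f)$ are
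bounded uniformly in $t$, $t'$, and $f$. There is $p_0$ such that, for $f\in\KK$, the
supremum defining $H_T(f)$ can be restricted to paths with at most $p_0$ switches.
\item As a functional on bounded functions with the uniform norm, $H_T$ is continuous at
every continuous function.
\item If every $f_k$ oscillates by at most $\omega\leq\theta/d$ on $[t,t']$, then
$H^\theta_{t,t'}(f)\leq d\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
A path with $p$ switches has gain at most $(p+1+T/u)\,\omega_f(u)$. Its cost is at least
$\lfloor p/d\rfloor\geq(p+1)/d-1$. If $\omega_f(u)<\theta/(2d)$, its value is therefore
at most
\[
 \theta\Bigl(1+\frac{T}{2du}-\frac{p+1}{2d}\Bigr).
\]
A path without switches has value at least $-2\|f\|_\infty$. One $u$ works for all
$f\in\KK$, which proves (i). One $u$ also works on a uniform neighborhood of a
continuous function. There $H_T$ is a supremum over paths with boundedly many switches,
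and hence is Lipschitz. This proves (ii). In case (iii), a path has value at most
$(p+1)\omega-\theta\lfloor p/d\rfloor\leq d\omega$.
\end{proof}

\section{Proofs}

\subsection{Reduction and class fluctuations}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Let $\GG^\circ$ be the identity component of $\GG$, and let $\tau$ be the first $i\geq1$
with $P_i(0)\in\GG^\circ$. This is a return time for a random walk on the finite group
$\GG/\GG^\circ$, so it has an exponential tail. Put $\bar\tau=\EE\tau$. Since
$\{\tau\geq i\}$ is independent of $A_i$, Minkowski's inequality gives
\[
 \|\log N(P_\tau)\|_{L^2}\leq\|\log N(A)\|_{L^2}\sum_{i\geq1}\PP(\tau\geq i)^{1/2}<\infty.
\]
By the almost sure convergence defining the exponents, the family $P_\tau$ has exponents
$\bar\tau L_j(z)$.

The cosets of $\GG^\circ$ are open in $\GG$. Hence a word $g$ with $g(0)\in\GG^\circ$,
cut at its successive returns to $\GG^\circ$, is a word of the new family. The values of
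these words at zero are Zariski dense in $\GG^\circ$. The new family therefore has
connected Zariski closure $\GG^\circ$.

By Puiseux's theorem, the algebraic closure $K$ of the fraction field of $\OO$ is the
union over $p$ of the fields of meromorphic germs in $t=z^{1/p}$. Choose a composition
series of $K^d$ under the new family. It is defined over one of these fields. The ring
$\OO_t$ of holomorphic germs in $t$ is a discrete valuation ring, so intersecting the
series with $\OO_t^d$ gives a flag of free direct summands. There is thus a deterministic
$Q\in\GL_d(\OO_t)$ such that $Q(t)^{-1}P_\tau(t^p)Q(t)$ is block triangular, with
diagonal blocks $A^{(i)}(t)$ that are irreducible over $K$.

On a small disc, each block satisfies Assumption~\ref{ass:moment}. Its Zariski closure
at zero is an image of $\GG^\circ$ and so is connected. By Burnside's theorem, its words
span the full matrix algebra over $K$, and hence over the meromorphic germs in $t$.
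Clearing denominators gives the second part of Assumption~\ref{ass:reduced}. The stated
identity follows from (F1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clt}]
Extend $(A_i)$ to a two-sided sequence and fix a class $k$. A connected group preserves
each component of an invariant finite union of subspaces, so $\rho_k$ is strongly
irreducible. Take $\alpha$ and $\rho'$ from (F2), and then $\nu$, $(x_i)$, and $\psi$
from (F3) for $g_i=\rho'(A_i)$. Define
\[
 S^k_j=\frac1\alpha\bigl(\log\|\rho'(P_j)x_0\|+\psi(x_j)-\psi(x_0)\bigr)-j\lambda_k.
\]
Doing this for every class gives a martingale in the filtration of $(A_i)$. Its
increments are square integrable, and they are stationary and ergodic because they are a
fixed function of the shifted sequence.

Set
\[
 Y_{a,b}=\frac1\alpha\log\|\rho'(P_{a,b})\|-(b-a)\lambda_k,
 \qquad
 \Delta_{a,b}=\frac1\alpha\log\frac{\|\rho'(P_{a,b})\|}{\|\rho'(P_{a,b})x_a\|}\geq0.
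\]
Then $Y$ is subadditive, and $Y_{a,b}=S^k_b-S^k_a+\Delta_{a,b}+O(1)$. By (F2), it
suffices to prove that $\max_{a\leq b\leq n}\Delta_{a,b}=\oP(\sqrt n)$. Since $\nu$
vanishes on proper subspaces, compactness gives
\begin{equation}\label{eq:nu}
 \lim_{u\to\infty}\ \sup_{\|g\|=1}\nu\{x:\log\|gx\|<-u\}=0.
\end{equation}
The point $x_a$ is independent of $(A_i)_{i>a}$. Hence the variables $\Delta_{a,b}$ are
tight, uniformly in $a$ and $b$.

For an integer interval $I$, let $Y_I$ be the maximum of $Y_{a,b}$ over $a\leq b$ in
$I$. On the event $Y_I>u$, choose the largest $a\in I$, and then the smallest $b\in I$,
with $Y_{a,b}>u$. The event that a given pair $(a,b)$ is chosen depends only on
$(A_i)_{i>a}$. Conditionally on those variables, \eqref{eq:nu} gives
$\Delta_{a,b}\leq C$ with probability at least $1/2$. As in Ottaviani's inequality, it
follows that
\begin{equation}\label{eq:ottaviani}
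 \PP(Y_I>u)\leq2\,\PP(\osc_IS^k>u-C).
\end{equation}

Divide $[0,n]$ into $M$ integer intervals $I$ of nearly equal length. Split $[a,b]$ at
the first and last grid points that it contains, if there are any. Subadditivity gives
\[
 \Delta_{a,b}\leq\max_{a'\leq b'\text{ on the grid}}\Delta_{a',b'}
 +2\max_I\,(Y_I+\osc_IS^k)+C.
\]
For fixed $M$, the first term is bounded in probability. For $\eta>0$,
\eqref{eq:ottaviani} and the invariance principle yield
\[
 \limsup_{n\to\infty}\PP\Bigl(\max_I\,(Y_I+\osc_IS^k)>\eta\sqrt n\Bigr)
 \leq3M\,\PP\bigl(\osc_{[0,1/M]}B_k\geq\eta/3\bigr).
\]
The right side tends to zero as $M\to\infty$, which completes the proof.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Fix $r_0\in(0,1)$ such that the closed disc of radius $r_0$ lies in $\DD$ and every
$s(E^k_{ij})$ is holomorphic near it. Write
\[
 A_i=s(\rho(A_i))+R_i,\qquad D^k_{a,b}=e_k\,s(\rho(P_{a,b})).
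\]
Then $R_i\in\rad$, $\|R_i\|_{r_0}\leq CN(A_i)$, and
$\|D^k_{a,b}\|_{r_0}\leq C\|\rho_k(P_{a,b})\|$. Since $s\circ\rho$ is multiplicative,
\begin{equation}\label{eq:expansion}
 P_{a,b}=\sum_{q\geq0}\ \sum_{a<i_1<\cdots<i_q\leq b}\ \sum_{k_0,\ldots,k_q}
 D^{k_q}_{i_q,b}\,R_{i_q}\,D^{k_{q-1}}_{i_{q-1},i_q-1}\cdots R_{i_1}\,D^{k_0}_{a,i_1-1}.
\end{equation}
For each $q$, there are at most $(mn)^{q+1}$ terms.

If $l$ is dominant and $k$ is not, then, uniformly over $a\leq b\leq n$,
\begin{equation}\label{eq:nondominant}
 \log\|\rho_k(P_{a,b})\|\leq(b-a)\lambda+S^l_b-S^l_a+\oP(\Gamma).
\end{equation}
To see this, apply Proposition~\ref{prop:clt}. On intervals of length at most
$\Gamma^{3/2}$, the increments of $S$ are uniformly $\oP(\Gamma)$ by tightness of
$f^\eps$. On longer intervals, the deficit $(\lambda-\lambda_k)(b-a)$ exceeds every
increment of $S^k-S^l$ with probability tending to one.

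We associate a path $\gamma$ on $[a/\Gamma^2,b/\Gamma^2]$ with each term of
\eqref{eq:expansion}. Replace each nondominant $k_j$ by the closest preceding dominant
entry, or by the first dominant entry if none precedes it. If there are no dominant
entries, use any one dominant class throughout. Take the times $i_j/\Gamma^2$ and merge
equal neighbors. By \eqref{eq:cost} and Lemma~\ref{lem:algebra}(i), the term has order
at least $\max\{w(\gamma),\lfloor q/d\rfloor\}$, and this number is at most $hq$.

Bound the factors of the term on the disc of radius $r_0$, using
Proposition~\ref{prop:clt}, \eqref{eq:max}, and \eqref{eq:nondominant}. Then apply
\eqref{eq:schwarz}. Because $\log n=o(\Gamma)$, there is a positive random variable
$\delta=\oP(1)$, common to all $a$, $b$, and all terms, such that the norm of the term
on $|z|\leq|\eps|^\theta$ is at most
\[
 (2mn)^{-(q+1)}\exp\Bigl((b-a)\lambda+\Gamma\bigl[\gain(\gamma,f^\eps)+(q+1)\delta
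 -\theta\max\{w(\gamma),\lfloor q/d\rfloor\}\bigr]\Bigr).
\]
Now $\theta\max\{w(\gamma),\lfloor q/d\rfloor\}\geq
\theta'w(\gamma)+(\theta-\theta')\lfloor q/d\rfloor$. With probability tending to one,
$\delta\leq(\theta-\theta')/d$, and then
\[
 (q+1)\delta-(\theta-\theta')\lfloor q/d\rfloor\leq d\delta
 \qquad\text{for every }q.
\]
The expression in square brackets is therefore at most
$H^{\theta'}_{a/\Gamma^2,\,b/\Gamma^2}(f^\eps)+d\delta$. The prefactors sum to at most
one over all terms, which proves the proposition.
\end{proof}

\subsection{Short blocks and cancellation}

Under Assumption~\ref{ass:reduced}, $\Lambda$ is a free $\OO$-module of rank $d^2$. Fix
a basis $(b_i)$. After reducing $r_0$, the matrices $b_i(z)$ form a basis of $M_d(\CC)$
for $0<|z|\leq r_0$. Let $|y|_z$ be the largest modulus of a coordinate of
$y\in M_d(\CC)$ in this basis. The structure constants of $\Lambda$ are holomorphic at
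zero, and $z^hM_d(\OO)\subset\Lambda$. Hence
\begin{equation}\label{eq:norms}
 |yy'|_z\leq C|y|_z|y'|_z,\qquad |y|_z\leq C|z|^{-h}\|y\|.
\end{equation}
The coordinates of an element $x\in\Lambda$ are holomorphic at zero. If $x$ is
holomorphic on $|z|<r$ and continuous on $|z|\leq r$, where $|\eps|<r\leq r_0$, the
maximum principle therefore gives
\begin{equation}\label{eq:coordinates}
 |x(\eps)|_\eps\leq Cr^{-h}\|x\|_r.
\end{equation}

Let $\mu_\ell=\ell^{-1}\sum_{i=0}^{\ell-1}\mu^{*i}$ be the law of a product whose length
is uniform on $\{0,\ldots,\ell-1\}$. The next lemma says that such a product rarely lies
near a given hyperplane. Its proof adapts Furstenberg's argument on subspaces of maximal
mass.\footnote{See \citet{BB25} for much stronger anti-concentration results on
algebraic groups.}

\begin{lemma}\label{lem:generic}
For every $\beta>0$, there are $\ell\geq1$ and $c>0$ with the following property. If $G$
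has law $\mu_\ell$, then for all sufficiently small $\eps\neq0$ and every linear form
$\varphi$ on $M_d(\CC)$,
\[
 \PP\Bigl(|\varphi(G(\eps))|\geq c\sup_{|y|_\eps\leq1}|\varphi(y)|\Bigr)\geq1-\beta.
\]
\end{lemma}

\begin{proof}
Let $\bar\Lambda=\Lambda/z\Lambda$, and denote images in this finite-dimensional algebra
by a bar. The images of the words span $\bar\Lambda$. They are units by
Lemma~\ref{lem:algebra}(ii), and they depend continuously on the word by
\eqref{eq:coordinates}. Let $\mathbf H$ be their Zariski closure in the group of units.
The homomorphism $\rho$ maps $\mathbf H$ onto the connected group $\rho(\GG)$. Its
kernel consists of unipotent elements by Lemma~\ref{lem:algebra}(i), and so is connected.
Hence $\mathbf H$ is connected.

It follows that, for every $j\geq1$, the $j$-th powers of the words span $\bar\Lambda$.
Indeed, a linear form vanishing on them vanishes on all $j$-th powers in $\mathbf H$.
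These include a neighborhood of the identity, so the form vanishes on $\mathbf H$.

For a subspace $V\subset\bar\Lambda$, let $m_\ell(V)=\mu_\ell\{g:\bar g\in V\}$. We
claim that
\begin{equation}\label{eq:escape}
 \lim_{\ell\to\infty}\ \sup_{V\neq\bar\Lambda}m_\ell(V)=0.
\end{equation}
Otherwise, let $j<\dim\bar\Lambda$ be minimal such that
$a=\limsup_\ell\sup_{\dim V=j}m_\ell(V)>0$. Distinct subspaces of dimension $j$ then
intersect in sets whose mass tends to zero uniformly. There is consequently a largest
integer $K\geq1$ for which, along some subsequence, there are sets $\mathcal F_\ell$ of
$K$ subspaces of dimension $j$ whose masses all tend to $a$. Along this subsequence,
maximality of $K$ implies that the masses of all other subspaces of dimension $j$ are
eventually below some $a'<a$.

The definition of $\mu_\ell$ gives
\[
 |m_\ell(V)-\EE\,m_\ell(\bar A^{-1}V)|\leq1/\ell.
\]
Applying this to each $V\in\mathcal F_\ell$ shows that left multiplication by $\bar A$
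permutes $\mathcal F_\ell$ with probability tending to one.

Choose finitely many words whose $K!$-th powers form a basis of $\bar\Lambda$. This
property is open. It therefore holds with a fixed positive probability when all their
factors are replaced by independent copies of $A$. For large $\ell$ in the subsequence,
there is thus a realization in which it holds and every factor permutes
$\mathcal F_\ell$. The resulting $K!$-th powers preserve each $V\in\mathcal F_\ell$, so
$V$ is a left ideal. But $V$ has positive mass and therefore contains a unit. This gives
$V=\bar\Lambda$, a contradiction, and proves \eqref{eq:escape}.

Choose $\ell$ so that the supremum in \eqref{eq:escape} is below $\beta$. If the lemma
failed for this $\ell$, there would be $\eps_i\to0$ and forms $\varphi_i$, of norm one
for $|\cdot|_{\eps_i}$, with $\PP(|\varphi_i(G(\eps_i))|<1/i)>\beta$. Along a
subsequence, the coefficients of $\varphi_i$ in the chosen bases converge to those of a
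nonzero form $\varphi$ on $\bar\Lambda$. The coordinates of $G(\eps_i)$ converge to
those of $\bar G$. Fatou's lemma then gives $\PP(\varphi(\bar G)=0)\geq\beta$, contrary
to the choice of $\ell$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Fix $\eta,\beta>0$. Choose a compact set $\KK\subset C([0,T],\RR^m)$ such that
$\PP(f^\eps\in\KK)\geq1-\beta$ for all small $\eps$, and take $p_0$ from
Lemma~\ref{lem:H}(i). Then choose $\theta\in(0,1/2)$, $\omega>0$, and an integer $M$, in
this order, so that
\begin{equation}\label{eq:parameters}
\begin{gathered}
 \theta(2h+1)(p_0+1)\leq\eta,\qquad 2p_0\omega\leq\eta,\\
 (d+4)\omega\leq\frac{\theta}{2d},\qquad \sup_{f\in\KK}\omega_f(T/M)\leq\omega.
\end{gathered}
\end{equation}
Take $\ell$ from Lemma~\ref{lem:generic}, with $\beta/(M+1)$ in place of $\beta$. Put
$r=|\eps|^\theta$ and $v=v_\eps$.

\smallskip
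\emph{Step 1: a multilinear bound.}
Let $n_0=\lfloor n/M\rfloor-2\ell$. Cut an initial segment of $A_1,A_2,\ldots$ into
consecutive blocks with products
\[
 G_0,\ U_1,\ G_1,\ \ldots,\ U_M,\ G_M.
\]
Each $U_j$ has length $n_0$. The lengths of the $G_j$ are uniform on
$\{0,\ldots,\ell-1\}$ and are independent of each other and of $(A_i)$. The products are
then independent, and each $G_j$ has law $\mu_\ell$. Their total length lies between
$n-C$ and $n$. The endpoints of the block $U_j$ are within $C$ of
$(j-1)T\Gamma^2/M$ and $jT\Gamma^2/M$.

Consider the multilinear map
\[
 \Phi(y_0,\ldots,y_M)=y_MU_M(\eps)\,y_{M-1}\cdots y_1U_1(\eps)\,y_0v,
\]
and let $\|\Phi\|$ be its norm with respect to $|\cdot|_\eps$ in each argument. Condition
on the $U_j$ and substitute $G_0(\eps),\ldots,G_M(\eps)$ one at a time. At each stage,
the norm of the current map is attained. Fixing maximizing values of its later arguments
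and a norming functional gives a linear form of the same norm in the next argument. By
Lemma~\ref{lem:generic}, the substitution retains at least a fraction $c$ of that norm,
with conditional probability at least $1-\beta/(M+1)$. The at most $C$ unused factors of
$P_n$ are controlled by \eqref{eq:max}. Hence, outside an event of probability $\beta$,
\begin{equation}\label{eq:step1}
 \log\|P_n(\eps)v\|\geq\log\|\Phi\|-\oP(\Gamma).
\end{equation}

\smallskip
\emph{Step 2: isolating a class in each block.}
From now on, suppose that $f^\eps\in\KK$. Choose a path with at most $p_0$ switches whose
value is at least $H_T(f^\eps)-\eta$. Round its times to multiples of $T/M$, delete
empty stretches, and merge equal neighbors. By \eqref{eq:parameters}, the resulting path
$\gamma$, with itinerary $(k_0,\ldots,k_p)$, satisfies
\begin{equation}\label{eq:goodpath}
 \gain(\gamma,f^\eps)-w(\gamma)\geq H_T(f^\eps)-2\eta.
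\end{equation}

Let $k$ be the class occupied by $\gamma$ on the $j$-th interval of the grid. Let $c_j$
be an entry of $\rho_k(U_j)$ of largest modulus, say in position $(u,u')$, and define
\begin{equation}\label{eq:Q}
 Q_j=c_j^{-1}\sum_{i=1}^{d_k}s(E^k_{iu})\,U_j\,s(E^k_{u'i}).
\end{equation}
Then $\rho(Q_j)=\rho(e_k)$, so $Q_j=e_k+Y_j$ with $Y_j\in e_k\rad e_k$. By
Proposition~\ref{prop:clt} and \eqref{eq:max},
\begin{equation}\label{eq:c}
 \sum_{j=1}^M\log|c_j|\geq n\lambda+\Gamma\gain(\gamma,f^\eps)-\oP(\Gamma).
\end{equation}

Outside an event whose probability tends to zero, we also have, for every $j$,
\[
 \log|c_j|\geq n_0\lambda-2\omega\Gamma,\qquad
 \log\|U_j\|_r\leq n_0\lambda+(d+1)\omega\Gamma.
\]
The first estimate follows from Proposition~\ref{prop:clt}. The second follows from
Proposition~\ref{prop:upper}, with $\theta'=\theta/2$, and Lemma~\ref{lem:H}(iii). For
small $\eps$, these estimates and \eqref{eq:parameters} give
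\[
 \|Y_j\|_r\leq\e^{(d+4)\omega\Gamma}\leq r^{-1/(2d)}.
\]

\smallskip
\emph{Step 3: removing the errors along a stretch.}
A product of $i$ factors taken from $Y_1,\ldots,Y_M$ has order at least
$\lfloor i/d\rfloor$. By \eqref{eq:schwarz}, its norm on $|z|\leq r^2$ is at most
\[
 r^{\lfloor i/d\rfloor-i/(2d)}\leq r^{-1}r^{i/(2d)}.
\]
In particular, the series $Q_j^{-1}=e_k+\sum_{i\geq1}(-Y_j)^i$ converges uniformly on
that disc. Its sum is $e_k(I+Y_j)^{-1}$, which belongs to $\Lambda$ by
Lemma~\ref{lem:algebra}(ii) and is the inverse of $Q_j$ in $e_k\Lambda e_k$.

For a stretch of $\gamma$ in class $k$, consisting of the grid intervals $j,\ldots,j'$,
set $Z=Q_j^{-1}\cdots Q_{j'}^{-1}$. Then
\begin{equation}\label{eq:Z}
 e_k=Z\,Q_{j'}\cdots Q_j.
\end{equation}
The expansion of $Z$ has at most $M^i$ monomials of degree $i$ in the $Y$'s. For small
$\eps$, it follows that
\[
 \|Z\|_{r^2}\leq C+r^{-1}\sum_{i\geq1}\bigl(Mr^{1/(2d)}\bigr)^i\leq r^{-1}.
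\]
Since $|\eps|<r^2$, \eqref{eq:coordinates} gives $|Z(\eps)|_\eps\leq Cr^{-(2h+1)}$. This
loss occurs once for each stretch, however many grid intervals the stretch contains.

\smallskip
\emph{Step 4: reconstructing the itinerary.}
For each of the finitely many itineraries with at most $p_0$ switches, fix elements
$x_i\in\Lambda$ attaining the minimum in \eqref{eq:cost}. For the itinerary of $\gamma$,
the element $F=e_{k_p}x_p\cdots x_1e_{k_0}$ then satisfies
\[
 \|F(\eps)v'\|\geq c|\eps|^{w(\gamma)}\qquad\text{for some unit vector }v'.
\]
The matrix $y=\eps^hv'v^*$ maps $v$ to $\eps^hv'$, and $|y|_\eps\leq C$ by
\eqref{eq:norms}.

Substitute \eqref{eq:Z} for each idempotent in $F$, and expand every $Q_j$ by
\eqref{eq:Q}. This expresses $c_1\cdots c_M\,F(\eps)yv$ as a sum of at most $d^M$ values
$\Phi(y_0,\ldots,y_M)$. In each of them, the arguments are products of boundedly many
factors. Exactly $p+1$ of these factors, in total, are of the form $Z(\eps)$. The others
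are lifted matrix units, the $x_i(\eps)$, and $y$, all of which are bounded in
$|\cdot|_\eps$. By \eqref{eq:norms} and \eqref{eq:parameters},
\[
 \prod_{j=0}^M|y_j|_\eps\leq Cr^{-(2h+1)(p_0+1)}\leq C\e^{\eta\Gamma}.
\]
Therefore
\[
 \log\|\Phi\|\geq\sum_{j=1}^M\log|c_j|-\Gamma\bigl(w(\gamma)+h+\eta\bigr)-C.
\]
Combining this with \eqref{eq:step1}, \eqref{eq:goodpath}, and \eqref{eq:c}, we obtain
\[
 \log\|P_n(\eps)v\|\geq n\lambda+\Gamma\bigl(H_T(f^\eps)-h-4\eta\bigr)
\]
with probability at least $1-2\beta-o(1)$. Since $\eta$ and $\beta$ are arbitrary, the
proposition follows.
\end{proof}

\subsection{The inverse-logarithmic law}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Fix $T>0$. For a unit vector $v$, set
\[
 \xi_b=\frac{\log\|P_b(\eps)v\|-b\lambda}{\Gamma},\qquad
 \zeta_{a,b}=\frac{\log\|P_{a,b}(\eps)\|-(b-a)\lambda}{\Gamma}.
\]
We first prove that $\xi_n$ and $\zeta_{0,n}$ are uniformly integrable, over $v$ and
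small $\eps$.

By Propositions~\ref{prop:upper} and~\ref{prop:lower} and Lemma~\ref{lem:H}(i), there is
$K>0$ such that, for all small $\eps$ and all unit vectors $v$,
\[
 \PP\Bigl(\max_{a\leq b\leq n}\zeta_{a,b}>K\Bigr)\leq\frac14,\qquad
 \PP(\xi_n<-K)\leq\frac14.
\]
Since $\xi_n\leq\xi_b+\zeta_{b,n}$, it follows that
$\PP(\min_{b\leq n}\xi_b<-2K)\leq1/2$.

Let $\tau_0=0$, and let $\tau_{i+1}$ be the first $b>\tau_i$ with
$\xi_b-\xi_{\tau_i}<-2K$. Let $R$ count the indices $i\geq1$ with $\tau_i\leq n$. The
preceding bound is uniform in $v$, so the strong Markov property gives
$\PP(R\geq i)\leq2^{-i}$. Moreover,
\[
 -\xi_n\leq(R+1)(2K+\Theta),\qquad
 \Theta=\Gamma^{-1}\max_{i\leq n}\bigl(\log N(A_i)+|\lambda|\bigr).
\]
We have $\EE\Theta^2\leq T\,\EE(\log N(A)+|\lambda|)^2$. H\"older's inequality thus
bounds the negative part of $\xi_n$ in $L^{3/2}$. Now restart instead whenever
$\zeta_{\tau_i,b}>K$. By submultiplicativity, the same argument bounds the positive part
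of $\zeta_{0,n}$ in $L^{3/2}$. Since $\xi_n\leq\zeta_{0,n}$, both variables are
uniformly integrable.

Choose $v=v_\eps$ to minimize $\EE\xi_n$. Concatenating independent blocks of length $n$
gives
\[
 \EE\xi_n\leq\frac n\Gamma\bigl(L_1(\eps)-\lambda\bigr)\leq\EE\zeta_{0,n}.
\]
Every subsequence has a further subsequence along which $(f^\eps,\xi_n,\zeta_{0,n})$
converges in law, say to $(B,\xi,\zeta)$. By the two propositions and
Lemma~\ref{lem:H}(ii),
\[
 H_T(B)-h\leq\xi\leq\zeta\leq H^{\theta'}_{0,T}(B)=\theta'H_T(B/\theta')
 \qquad\text{a.s., for each }\theta'\in(0,1).
\]
Letting $\theta'\uparrow1$ gives $\zeta\leq H_T(B)$. In particular, $H_T(B)$ is
integrable. Uniform integrability and $n/\Gamma^2\to T$ now yield
\[
 \frac{\EE H_T(B)-h}{T}
 \leq\liminf_{\eps\to0}\Gamma\bigl(L_1(\eps)-\lambda\bigr)
 \leq\limsup_{\eps\to0}\Gamma\bigl(L_1(\eps)-\lambda\bigr)
 \leq\frac{\EE H_T(B)}{T}.
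\]
The two middle terms do not depend on $T$, and they differ by at most $h/T$ for every
$T$. They are therefore equal, which proves \eqref{eq:formula}.

If the Brownian motions of all dominant classes coincide, then $H_T(B)=B_k(T)$ for any
dominant $k$, and $\kappa_1=0$. Otherwise, let $\sigma^2=\Var(B_k(1)-B_l(1))>0$ for two
dominant classes. On consecutive intervals of length $u$, follow whichever of $B_k$ and
$B_l$ has the larger increment. The expected gain per interval is
$\sigma\sqrt{u/(2\pi)}$, and by \eqref{eq:costbounds} the cost per interval is at most
$h$. Optimizing over $u$ gives $\kappa_1\geq\sigma^2/(8\pi h)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:formula} to the families in Proposition~\ref{prop:reduction}.
Their top exponents are continuous at zero, so those with
$L_1^{(i)}(0)<\bar\tau\lambda$ do not attain the maximum for small $t$. Since
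$\log(1/|t^p|)=p\log(1/|t|)$, the limit $\kappa_1$ exists and is given by
\eqref{eq:general}. It is finite and nonnegative.

Suppose that $\kappa_1>0$. Then some block in \eqref{eq:general} has two dominant
classes. Hence $P_\tau(0)$ has two composition factors with top exponent
$\bar\tau\lambda$. Their tensor product is a subquotient of the second exterior power
and has top exponent $2\bar\tau\lambda$. By (F1), $L_2(0)=L_1(0)$. Thus $\kappa_1=0$ if
$d=1$ or $L_1(0)>L_2(0)$.

Finally, $\wedge^jA$ satisfies Assumption~\ref{ass:moment} and has top exponent
$L_1+\cdots+L_j$. At zero, this exponent is simple if $j=d$ or $L_j(0)>L_{j+1}(0)$.
Applying the preceding conclusions to each $\wedge^jA$ and taking differences proves the
theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:riesz}]
The bounded function $L_1$ is the decreasing limit of the subharmonic functions
$2^{-j}\EE\log\|P_{2^j}(z)\|$, and so is subharmonic. Let $u(\Gamma)$ be its mean on the
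circle $|z|=\e^{-\Gamma}$. By Jensen's formula, $u$ is convex and its right derivative is
$-\mathfrak m\{|z|<\e^{-\Gamma}\}$. By Theorem~\ref{thm:main},
$u(\Gamma)=\lambda+(\kappa_1+o(1))/\Gamma$. The derivative lies between the difference
quotients over $[(1-\eta)\Gamma,\Gamma]$ and $[\Gamma,(1+\eta)\Gamma]$. Letting
$\Gamma\to\infty$ and then $\eta\downarrow0$ shows that it equals
$-(\kappa_1+o(1))/\Gamma^2$.
\end{proof}

\subsection{Explicit coefficients}

\begin{proof}[Proof of Proposition~\ref{prop:diagonal}]
The classes are the $d$ coordinates, and $e_k(0)$ is the coordinate projection $E_{kk}$.
Set $Q=\sum_ke_kE_{kk}$. Then $Q(0)=I$ and $e_kQ=QE_{kk}$, which proves the first claim
of (i).

Under the independence condition, $\supp\mu$ contains $DC$ for every $D$ in the support
of $A(0)$ and every $C$ in the support of $A(0)^{-1}A$. By
Lemma~\ref{lem:algebra}(ii), $\Lambda$ contains $(DC)(D'C)^{-1}=DD'^{-1}$ for any two
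such matrices $D$ and $D'$. These constant diagonal matrices separate the coordinates, so
they generate all the $E_{kk}$. This proves (i).

For (ii), replace $A$ by $Q^{-1}AQ$. The group $\GG$ is a closed group of diagonal
matrices, and its characters are positive on a Zariski dense subset. Its character group
is therefore torsion-free, so $\GG$ is connected. Since $\Lambda$ contains the $E_{kk}$,
it contains $z^{w_{ij}}E_{ji}$ whenever $w_{ij}<\infty$, and also all products of these
elements. Hence
\[
 \Lambda=\bigoplus_{i,j}z^{\bar w_{ij}}\OO E_{ji},
\]
because the right side is an algebra containing $\supp\mu$.
Assumption~\ref{ass:reduced} follows. Taking $e_k=E_{kk}$ in \eqref{eq:cost} gives the
stated costs. The formulas for $\lambda_k$ and $\Sigma$ hold because
$\log\|\rho_k(P_n)\|$ is a sum of independent copies of $X_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cycle}]
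The case $\sigma=0$ is covered by Theorem~\ref{thm:formula}. The expectation
$\EE H_T(B)=\EE[H_T(B)-B_1(T)]$ depends only on the law of the differences $B_k-B_1$. We
may thus assume that $B_1,\ldots,B_q$ are independent, each with variance $\sigma^2/2$
per unit time. We use the classical correspondence between last passage values and queues
\citep{GW91}, here for a closed ring.

Let $w_k$ be the length of the edge $k-1\to k$, with indices modulo $q$. Fix an integer
$R\geq1$, and let $\Pi_1,\ldots,\Pi_q$ be independent Poisson processes of rate
$\sigma^2R^2/2$. Consider integer variables $x_k(t)$ with nonnegative gaps
\[
 g_k=x_k-x_{k-1}+Rw_k.
\]
At a jump of $\Pi_k$, decrease $x_k$ by one if $g_k>0$. Otherwise, call the jump
\emph{blocked}. The gaps sum to $RW$, and an unblocked jump moves one unit from $g_k$ to
$g_{k+1}$. Each gap vector has equally many incoming and outgoing moves, so the uniform
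distribution is stationary. Under it,
\[
 \PP(g_1=0)=\frac{q-1}{RW+q-1}.
\]

The update at a jump of $\Pi_k$ is $x_k\leftarrow\max\{x_k-1,\,x_{k-1}-Rw_k\}$. By
induction over the jumps,
\[
 x_k(t)=\max_\gamma\bigl\{x_{k_0}(0)-\gain(\gamma,\Pi)-Rw(\gamma)\bigr\},
\]
where the maximum is over paths on $[0,t]$ ending in class $k$, and $k_0$ is the initial
class of $\gamma$. The initial values $x_k(0)$ differ by at most $RW$, and prescribing
the final class costs at most $RW$. Let
$f^R_k(t)=(\sigma^2R^2t/2-\Pi_k(t))/R$, and let $U$ count the blocked jumps of $\Pi_1$ up
to time $T$. Since $x_1(T)-x_1(0)=U-\Pi_1(T)$, we obtain
\begin{equation}\label{eq:queue}
 |H_T(f^R)-f^R_1(T)-U/R|\leq2W
\end{equation}
for every initial state. With stationary initial gaps,
\[
 \frac{\EE U}{R}=\frac{\sigma^2RT(q-1)}{2(RW+q-1)}
 \longrightarrow\frac{\sigma^2T(q-1)}{2W}\qquad\text{as }R\to\infty.
\]

By \eqref{eq:queue}, changing the initial state changes $U/R$ by at most $4W$. Thus
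$\EE U\leq CR$ from every initial state. Applying the Markov property at each blocked
jump gives $\EE U^2\leq CR+2C^2R^2$. Hence $H_T(f^R)$ is bounded in $L^2$. It converges
in law to $H_T(B)$ by Donsker's theorem and Lemma~\ref{lem:H}(ii). Taking expectations
in \eqref{eq:queue} and letting $R\to\infty$ gives
\[
 \Bigl|\EE H_T(B)-\frac{\sigma^2T(q-1)}{2W}\Bigr|\leq2W.
\]
The result follows from Theorem~\ref{thm:formula}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Conjugate by the matrix $Q$ of Proposition~\ref{prop:diagonal}. If $W<\infty$, then
Proposition~\ref{prop:cycle} with $q=2$ gives $\kappa_1=\sigma^2/(2W)$. If $W=\infty$,
the conjugated family is triangular. In that case, (F1) and the one-dimensional case of
Theorem~\ref{thm:main} give $\kappa_1=0$. Theorem~\ref{thm:main} also gives
$\kappa_2=-\kappa_1$.

Since $Q(0)=I$, the conjugation changes each of $b_{12}$ and $b_{21}$ by a fixed multiple
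of $a_1-a_2$. Under the last hypothesis of the corollary, neither of the resulting
coefficients vanishes almost surely. Hence $w_{12}=w_{21}=1$.
\end{proof}

\end{document}
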